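\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{prob}[theo]{{\sc Problem}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{remark}[theo]{{\sc Remark}}
\numberwithin{equation}{section}

\title[Gibbs measure for the Schr\"odinger map flow]
{On the invariance of the Gibbs measure for the one-dimensional Schr\"odinger map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the Schr\"odinger map flow from the circle into the sphere for Brownian initial data, and show that it preserves the Gibbs measure and is unique among solutions whose laws are dominated by that measure. Passing to a parallel frame, we deduce that white noise on the circle is invariant for the focusing cubic Schr\"odinger equation, understood in a geometric weak sense and modulo phase.
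\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Schr\"odinger map flow into $S^2$ in thermal equilibrium. First, we show that almost every Brownian loop launches a global solution, and that these solutions form a unique measure-preserving flow. Second, we transfer this result to the cubic nonlinear Schr\"odinger equation (NLS) with white noise data. Our starting point is the correspondence of Rodnianski, Rubinstein and Staffilani \cite{RRS} between maps of the circle and periodic NLS. They used it to carry estimates from NLS to maps, and we use it in the opposite direction.

The flow, also known as the continuum Heisenberg model, is
\begin{equation}\label{SM}
m_t=m\times m_{xx}=\pa_x(m\times m_x),\qquad m(t,x)\in S^2 .
\end{equation}
Fix $\ell>0$ and $A\in SO(3)$. We call $f:\R\to\R^3$ \emph{twisted} if $f(x+\ell)=Af(x)$. Maps of the circle correspond to $A=I$. The spaces $C^k$ and $H^s$ below consist of twisted functions, and $\ip{f,g}=\int_0^\ell f\cdot g\,dx$.

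The Gibbs measure, formally $Z^{-1}\exp(-\frac12\int_0^\ell|m_x|^2)\,dm$, is the Brownian loop measure $\mu=\mu_A$. Let $p_x$ be the kernel of $\exp(\frac x2\Delta_{S^2})$ with respect to normalized area. For $x_0<\dots<x_n=x_0+\ell$ the points $a_i=m(x_i)$ have law
$$
Z_A^{-1}\prod_{i=0}^{n-1}p_{x_{i+1}-x_i}(a_i,a_{i+1})\,da_i,\qquad a_n=Aa_0 .
$$
Since $\ell$ is arbitrary, scaling gives every temperature.

A Brownian loop does not lie in $H^{1/2}$, so the current $m\times m_x$ needs a definition. In the manner of Russo and Vallois \cite{RV} we set
$$
j_h(m)=h^{-1}m\times m(\cdot+h),\qquad j(m)=\lim_{n\to\infty}j_{2^{-n}}(m)\quad\hbox{in }H^{-1},
$$
whenever the limit exists. For $\mu$-almost every $m$ it exists and is the It\^o differential $m\times dm$. A \emph{weak solution} is a continuous twisted map $m:\R\times\R\to S^2$ such that $j(m)\in L^2_{loc}(\R,H^{-1})$ and $m_t=\pa_xj(m)$ in distributions. A random weak solution is \emph{admissible} if on each bounded time interval the laws of $m(t)$ are at most $C\mu$ for some constant $C$. This is the usual compressibility condition for flows of rough vector fields \cite{Am}.

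For a smooth solution, let $e_1,\ e_2=m\times e_1$ be an orthonormal tangent frame which is parallel in $x$. Then $q=m_x\cdot e_1+i\,m_x\cdot e_2$ satisfies
\begin{equation}\label{NLS}
iq_t+q_{xx}+\big(\tfrac12|q|^2-c(t)\big)q=0
\end{equation}
for some real function $c(t)$, and every smooth solution of \eqref{NLS} arises in this way \cite{Ha,CSU}. We call $m$ a \emph{development} of $q$. The class $[q]$ of $q$ modulo constant phases and the class of $m$ modulo rotations determine each other. The function $c(t)$ only affects the phase, and it allows for the renormalization that is needed below $L^2$ \cite{GO}. Brownian motion on $S^2$ is the stochastic development of complex white noise \cite{Hs}.

We recall some earlier work. Smooth maps of the circle evolve globally, even into general Riemann surfaces \cite{RRS}. Jerrard and Smets \cite{JS} studied weak solutions in $H^{1/2}$. Gussetti and Hofmanov\'a \cite{GH} constructed stationary solutions of finite energy. For wave maps, Brownian data were treated in \cite{BLS,BJ,Br}. On the NLS side, Bourgain \cite{B} proved invariance of the Gibbs measure of NLS, which is one derivative smoother than white noise. The renormalized equation is globally well-posed for certain Gaussian data below $L^2$ \cite{CO} and in the spaces $\mathcal FL^p$, $p<\infty$ \cite{OW}. None of these results reaches white noise. White noise is known to be invariant for KdV \cite{QV,KMV2} and for fourth order NLS \cite{OTW}, and it is a weak limit of invariant measures for cubic NLS \cite{OQV}. The closest work is that of Killip, Murphy and Visan \cite{KMV1}, who solved integrable lattice analogues, on $\Z$, of the following two problems.

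\begin{prob}\label{Prob}{\rm(See \cite{KMV1,OQV}.)}
{\rm(a)} Construct the dynamics of \eqref{SM} for Gibbs distributed data and prove that the measure is invariant. {\rm(b)} Do the same for the focusing cubic NLS and white noise.
\end{prob}

Our first result settles (a) on the circle.

\begin{theo}\label{MainOne}
Let $\ell>0$ and $A\in SO(3)$. There is a Borel map $m_0\mapsto(\Psi_tm_0)_{t\in\R}$ with the following properties.
\begin{enumerate}
\item For $\mu$-almost every $m_0$, the path $\Psi_tm_0$ is a weak solution with initial value $m_0$. It is locally H\"older of every order below $1/4$ in $t$ and below $1/2$ in $x$.
\item Each $\Psi_t$ preserves $\mu$, and $\Psi_{t+s}=\Psi_t\circ\Psi_s$ almost everywhere.
\item Every admissible solution satisfies $m(t)=\Psi_tm(0)$ for all $t$, almost surely.
\end{enumerate}
\end{theo}

Uniqueness identifies this flow as the continuum limit of the ordinary, non-integrable, Heisenberg chain.

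\begin{cor}\label{Chain}
Let $A=I$ and $h=\ell/N$. Let $S_i(t)\in S^2$, $i\in\Z/N\Z$, solve
$$
\dot S_i=h^{-2}S_i\times(S_{i+1}+S_{i-1}),
$$
with initial law proportional to $\exp(-\sum|S_{i+1}-S_i|^2/2h)\prod dS_i$. Put $m^N(t,x)=S_{\lfloor x/h\rfloor}(t)$. Then $m^N$ converges in law in $C(\R,H^{-1})$ to $\Psi_tm_0$, where $m_0$ has law $\mu$.
\end{cor}

Let $B$ be a complex Brownian motion with standard real and imaginary parts. Periodic white noise is the $\ell$-periodic extension of $dB/dx$ from one period, and we denote by $\nu$ the law of its class modulo phase. We call a process $[q(t)]$ an \emph{admissible solution} of \eqref{NLS} if two conditions hold. Its laws are at most $C\nu$ on each bounded time interval. Moreover, there is a random weak solution $m$ of \eqref{SM}, with a random time-independent twist, such that for each $t$ the map $m(t)$ is almost surely a development of $q(t)$.

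\begin{theo}\label{MainTwo}
There are $\nu$-preserving Borel maps $\Sigma_t$, with $\Sigma_{t+s}=\Sigma_t\circ\Sigma_s$ almost everywhere, such that $\Sigma_t[q_0]$ is an admissible solution of \eqref{NLS} with initial value $[q_0]$ when $[q_0]$ has law $\nu$. Every admissible solution satisfies $[q(t)]=\Sigma_t[q(0)]$ almost surely, for each $t$.
\end{theo}

\begin{remark}{\rm
Theorem \ref{MainTwo} answers (b) on the circle only in the sense just defined. We do not construct the overall phase, and we do not prove that solutions with mollified or Fourier truncated data converge.}
\end{remark}

We now describe the proofs. The current $j$ is the angular velocity of the parallel frame, so it is a connection for which $m$ is parallel: $m_x=j\times m$. We approximate \eqref{SM} by ordinary differential equations whose Hamiltonians are built from the holonomy of the Lax connection of Takhtajan \cite{T}. This is the method of commuting flows of Killip and Visan \cite{KV}, which was applied to NLS in \cite{HKV} and combined with an invariant measure in \cite{KMV2}. The main observation is that these auxiliary flows act on $j$ by gauge transformations. This survives mollification, with an error controlled by the $H^{-1}$ norm of the failure of $m$ to be parallel. For Brownian loops that error tends to zero, and both invariance and uniqueness follow.

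Periodic white noise develops into a twisted loop whose parallel frame has trivial holonomy. Such loops form a null set for the measures $\mu_A$ averaged over $A$. We move between trivial and uniformly distributed holonomy by the transformation $q\mapsto e^{i\theta x}q(t,x-2\theta t)$ of \cite[\S3]{RRS}, which we justify for weak solutions.

Section \ref{SecLoops} collects the facts about Brownian loops that we need. Section \ref{SecFlow} proves Theorem \ref{MainOne} and Corollary \ref{Chain}, and Section \ref{SecNoise} proves Theorem \ref{MainTwo}. Section \ref{SecOther} describes the obstacles for other domains and targets.

\section{Brownian maps of the circle into the sphere}\label{SecLoops}

Let $\W$ be the law of stationary Brownian motion on $S^2$, with filtration $\mathcal F_x$. Under $\W$ the process $J=\int m\times dm$ is a martingale with covariance $(I-m\otimes m)\,dx$, and
\begin{equation}\label{Ito}
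dm=dJ\times m-m\,dx .
\end{equation}
The measure $\mu$ is translation invariant. On an interval $[a,b]$ of length $\ell/2$ it has the density $Z_A^{-1}p_{\ell/2}(m(b),Am(a))$ with respect to $\W$, which is bounded uniformly in $A$. Thus local moment bounds pass from $\W$ to $\mu$. By a partition of unity and the Burkholder inequality, for $2\le p<\infty$,
\begin{equation}\label{Moments}
\|m(x)-m(y)\|_{L^p(\mu)}\le C_p|x-y|^{1/2},\qquad
\|\ip{f,J_x}\|_{L^p(\mu)}\le C_p\|f\|_{L^2}.
\end{equation}

Fix a smooth even probability density $\rho$ supported in $[-1,1]$. Write $f^\eps=\rho_\eps*f$, where $\rho_\eps=\eps^{-1}\rho(\cdot/\eps)$.

\begin{lem}\label{Current}
For $\mu$-almost every $m$ the current $j=j(m)$ exists and equals $J_x$. For $h>0$ and small $\eps>0$,
$$
\E\|j_h-j\|_{H^{-1}}^2\le Ch,\qquad
\E\|r^\eps\|_{H^{-1}}^2\le C\eps,\quad\hbox{where } r^\eps:=m^\eps_x-j^\eps\times m^\eps .
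$$
\end{lem}

\begin{proof}
If $\E\ip{f,Y}^2\le\delta\|f\|_{L^2}^2$ for all $f$, then summing over the eigenfunctions of $-\pa_x^2$ gives $\E\|Y\|_{H^{-1}}^2\le C\delta$. To check this hypothesis for the local expressions below, we may assume that $f$ has short support and work under $\W$. We may also assume that $h$ is small.

Write $m(x)\times m(x+h)=J(x+h)-J(x)+\xi(x)$, where
$$
\xi(x)=\int_x^{x+h}(m(x)-m(y))\times dm(y).
$$
Then $\E|\xi(x)|^2\le Ch^2$. Also $\E[\xi(x)|\mathcal F_x]=0$, because $\E[m(x+h)|\mathcal F_x]=e^{-h}m(x)$. Values of $\xi$ at distance more than $h$ are therefore uncorrelated, and $\E\ip{f,\xi/h}^2\le Ch\|f\|_{L^2}^2$. By \eqref{Moments}, the coefficient of $h^{-1}(J(\cdot+h)-J)-J_x$ at frequency $n$ has second moment at most $C\min(1,h^2n^2)$. Summation gives $\E\|j_h-J_x\|_{H^{-1}}^2\le Ch$. The Borel--Cantelli lemma then gives $j=J_x$.

Next put $a=m(x-\eps)$. By \eqref{Ito},
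$$
r^\eps(x)=\int\rho_\eps(x-y)\,dJ(y)\times(m(y)-a)+j^\eps(x)\times(a-m^\eps(x))-m^\eps(x),
$$
so $\E|r^\eps(x)|^2\le C$. By the Markov property and rotation invariance, $\E[r^\eps(x)|\mathcal F_{x-\eps}]=\gamma a$ for some number $\gamma$. Reflection of the parameter about $x$ preserves $\W$ and changes the sign of $r^\eps(x)$. Hence
$$
2\gamma=\E\big[r^\eps(x)\cdot(m(x-\eps)-m(x+\eps))\big]=O(\eps^{1/2}).
$$
The variables $r^\eps(x)-\gamma m(x-\eps)$ are uncorrelated at distance more than $2\eps$. Thus $\E\ip{f,r^\eps}^2\le C\eps\|f\|_{L^2}^2$.
\end{proof}

Let $R:\R\to SO(3)$ be $C^1$ with $R(x+\ell)=AR(x)A^{-1}$, and define $\omega$ by $R_xR^{-1}=\omega\times$. Multiplication by $R$ is bounded on $H^{-1}$. It follows directly from the definition that, whenever $j(m)$ exists,
\begin{equation}\label{Gauge}
j(Rm)=Rj(m)+\omega-(\omega\cdot Rm)Rm .
\end{equation}
This identity is deterministic, so $R$ may depend on $m$.

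The next formula is the classical KMS condition \cite{GV} for $\mu$.

\begin{lem}\label{KMS}
Let $F$ be a $C^1$ function on the Banach space $C^0$, with $F$ and $DF$ bounded on the unit ball. For every smooth twisted $\vp$,
$$
\int DF(m)[\vp\times m]\,d\mu=\int F(m)\ip{\vp_x,j(m)}\,d\mu .
$$
\end{lem}

\begin{proof}
We may assume that $\vp$ is supported, modulo $\ell$, inside an interval $[a,b]$ of length $\ell/2$. Let $R_s=\exp(s\vp\times)$, so that $\omega_s=s\vp_x+O(s^2)$. Under $\W$, the process $R_sm$ is a Brownian motion on $S^2$ with the drift field $p\mapsto\omega_s\times p$. By Girsanov's theorem its law has density
$$
\exp\Big(\int_a^b\omega_s\cdot dJ-\frac12\int_a^b|\omega_s\times m|^2dx\Big).
$$
The same holds under $\mu$. Indeed, $R_s$ fixes $m(a)$ and $m(b)$, and both the density of $\mu$ on $[a,b]$ and the conditional law of the rest of the loop depend only on these two points. Now differentiate $\int F(R_sm)\,d\mu$ at $s=0$.
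\end{proof}

\section{The flow of Brownian maps of the circle}\label{SecFlow}

We first construct the auxiliary flows. Since we will mollify, we define them for all $u\in C^0$, not only for maps into $S^2$.

Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices and put $\hat a=-\frac i2a\cdot\sigma$, so that $[\hat a,\hat b]=\widehat{a\times b}$. Let $\mathsf A\in SU(2)$ be a lift of $A$. For $\ka\ge1$ let $T(x,y)$ be the transfer matrix, from $y$ to $x$, of
\begin{equation}\label{Lax}
\psi_x=U\psi,\qquad U=i\ka\hat u=\tfrac\ka2\,u\cdot\sigma .
\end{equation}
The normalized holonomy is
$$
M(x)=e^{-\ka\ell/2}\mathsf A^{-1}T(x+\ell,x)=:\Delta I+w(x)\cdot\sigma .
$$
It satisfies $M_x=[U,M]$ and $M(x+\ell)=\mathsf AM(x)\mathsf A^{-1}$. Hence $\Delta\in\mathbb C$ is independent of $x$, while $w$ is twisted and $w_x=i\ka\,u\times w$. If $|u|\le1$ then $\|M\|\le1$. The variation formula
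\begin{equation}\label{Var}
\delta T(b,a)=\int_a^bT(b,y)\,\delta U(y)\,T(y,a)\,dy
\end{equation}
gives $D\Delta(u)[v]=\frac\ka2\ip{w,v}$. Put
$$
H=-\ka\log(|\Delta|^2+\ka^{-1}),\qquad z=\frac{\bar\Delta\,w}{|\Delta|^2+\ka^{-1}},
$$
$$
\Omega=-\ka^2\operatorname{Re}z,\qquad K=K_\ka=\ka\operatorname{Im}z .
$$
These do not depend on the choice of lift, and
\begin{equation}\label{Ids}
DH(u)[v]=\ip{\Omega,v},\qquad K_x=\Omega\times u,\qquad \Omega_x=\ka^2u\times K .
\end{equation}
By the Dyson series for $T$, the maps $\Omega,K:C^0\to C^1$ are smooth. They and their derivatives are bounded on bounded sets.

Let $\Phi_s=\Phi^\ka_s$ be the flow in $C^0$ of the ordinary differential equation
$$
\pa_su=\Omega(u)\times u=\pa_xK(u).
$$
It preserves $|u(x)|$, so it is global. We have $\Phi_su=R_su$, where $\pa_sR_s=\Omega\times R_s$ and $R_0=I$. The map $u\mapsto R_s$ is continuous from $C^0$ to $C^1$ and bounded on bounded sets. The associated $\omega_s$ satisfies
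$$
\pa_s\omega_s=\Omega\times\omega_s+\Omega_x,\qquad\omega_0=0 .
$$
By \eqref{Ids}, $\pa_s(\omega_s\cdot\Phi_su)=\Omega_x\cdot\Phi_su=0$. So \eqref{Gauge} becomes the transformation law of a connection:
\begin{equation}\label{Conn}
j(\Phi_sm)=R_sj(m)+\omega_s .
\end{equation}
The next lemma shows that the linearized flow obeys the same law, up to the failure of $u$ to be parallel.

\begin{lem}\label{Key}
Let $u,k\in C^1$ with $|u|\le1$, and put $r=u_x-k\times u$. For $|s|\le s_0$,
$$
|D\Delta(u)[k_x]|+\big\|D\Phi_s(u)[k_x]-\pa_x(R_sk+\omega_s)\big\|_{H^{-1}}\le C\|r\|_{H^{-1}},
$$
where $C$ depends only on $\ka$, $\ell$ and $s_0$.
\end{lem}

\begin{proof}
Let $V=i\ka\hat k+\ka^2\hat u$. The variation of $U$ in the direction $k_x$ is
$$
i\ka\hat k_x=V_x-[U,V]-\ka^2\hat r .
$$
The first two terms contribute an exact derivative to \eqref{Var}. Hence
$$
\delta M(x)=[V(x),M(x)]-\ka^2e^{-\ka\ell/2}\mathsf A^{-1}\int_x^{x+\ell}T(x+\ell,y)\,\hat r(y)\,T(y,x)\,dy .
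$$
Decompose
\begin{equation}\label{Split}
r=r_0+\pa_xr_1,\qquad r_0=(1-\pa_x^2)^{-1}r,\quad r_1=-\pa_xr_0 .
\end{equation}
Both $r_0$ and $r_1$ have $L^2$ norm at most $\|r\|_{H^{-1}}$. After an integration by parts, the integral is at most $C(|r_1(x)|+\|r\|_{H^{-1}})$. Taking the trace gives the bound on $D\Delta$. The traceless part gives
$$
\delta z=(i\ka k+\ka^2u)\times z+O_{L^2}(\|r\|_{H^{-1}}).
$$
By \eqref{Ids}, it follows that
\begin{equation}\label{DK}
DK(u)[k_x]=\Omega\times k+\Omega_x+e,\qquad \|e\|_{L^2}\le C\|r\|_{H^{-1}} .
\end{equation}

Now let $u(s)=\Phi_su$ and $v(s)=D\Phi_s(u)[k_x]$. The linearized equation shows that $v(s)=\pa_xk(s)$, where
$$
k(s)=k+\int_0^sDK(u(s'))[v(s')]\,ds'\in C^1 .
$$
Put $r(s)=u(s)_x-k(s)\times u(s)$. By \eqref{DK}, $\pa_sk=\Omega\times k+\Omega_x+e$ with $\|e(s)\|_{L^2}\le C\|r(s)\|_{H^{-1}}$. The Jacobi identity gives
$$
\pa_sr=\Omega\times r-e\times u .
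$$
Since $\Omega$ is bounded in $C^1$, Gronwall's inequality yields $\|r(s)\|_{H^{-1}}\le C\|r(0)\|_{H^{-1}}$. Finally, $d=k(s)-R_sk-\omega_s$ solves $\pa_sd=\Omega\times d+e$ with $d(0)=0$. Hence $\|d\|_{L^2}\le C\|r(0)\|_{H^{-1}}$.
\end{proof}

\begin{lem}\label{Inv}
The flow $\Phi^\ka_s$ preserves $\mu$.
\end{lem}

\begin{proof}
Let $F$ be as in Lemma \ref{KMS}, and let $G(u)=g(\ip{\vp_1,u},\dots,\ip{\vp_n,u})$ with $g$ and $\vp_a$ smooth. Apply that lemma to $F\pa_ag$ and $\vp_a$, and sum over $a$. The term $\sum_{a,b}\pa_a\pa_bg\,\ip{\vp_b,\vp_a\times m}$ vanishes by antisymmetry, so
$$
\int DF[\nabla G\times m]\,d\mu=\int F\ip{\pa_x\nabla G,j}\,d\mu .
$$
Take $G(u)=H(P_nu^\eps)$, where $P_n$ are the spectral projections of $-\pa_x^2$, and let $n\to\infty$. This gives
$$
\int DF\big[\Omega(m^\eps)^\eps\times m\big]\,d\mu=\int F\ip{\Omega(m^\eps)_x,j^\eps}\,d\mu .
$$
By \eqref{Ids}, with $K=K(m^\eps)$,
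$$
\ip{\Omega(m^\eps)_x,j^\eps}=\ka^2\ip{K,m^\eps_x-r^\eps}=-\ka^2\ip{K,r^\eps},
$$
because $K_x\cdot m^\eps=0$. By Lemma \ref{Current} this tends to zero in $L^2(\mu)$. Hence $\int DF[\Omega(m)\times m]\,d\mu=0$. Replacing $F$ by $F\circ\Phi_s$ shows that $\int F\circ\Phi_s\,d\mu$ is constant in $s$.
\end{proof}

Next we show that the auxiliary currents converge to $j$. The proof uses the projective form of \eqref{Lax}, known as the bicycle equation \cite{BLPT}.

\begin{lem}\label{Static}
For smooth twisted $\vp$, we have $\ip{\vp,K_\ka}\to\ip{\vp,j}$ in $L^2(\mu)$ as $\ka\to\infty$.
\end{lem}

\begin{proof}
Put $\eta=\ka^{-2/5}$. By \eqref{Moments}, the H\"older seminorm of $m$ of order $0.45$ has all moments. So, outside an event of probability $O(\ka^{-p})$ for every $p$,
\begin{equation}\label{Good}
|m(x)-m(y)|\le\eta(1+\ka|x-y|)\quad\hbox{for all }x,y .
\end{equation}
Since $|K_\ka|\le C\ka^{3/2}$ always, the exceptional event is negligible. We assume \eqref{Good} and take $\ka$ large.

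If $\psi\ne0$ solves \eqref{Lax} with $u=m$, the unit vector $n=\psi^*\sigma\psi/|\psi|^2$ satisfies
\begin{equation}\label{Bike}
n_x=\ka(m-(m\cdot n)n),\qquad \pa_x\log|\psi|=\tfrac\ka2\,m\cdot n .
\end{equation}
Let $E_\pm f(x)=\int_0^\infty\ka e^{-\ka a}f(x\pm a)\,da$ and $m_\pm=E_\pm m$, so that $|m_\pm-m|\le2\eta$. The contraction principle in the ball $\|n-m\|_{C^0}\le3\eta$ gives twisted solutions of
\begin{equation}\label{Fix}
n_\pm=m_\pm+E_\pm\big(\tfrac12|m-n_\pm|^2n_\pm\big).
\end{equation}
They satisfy
$$
\pa_x|n_\pm|^2=\mp\ka(|n_\pm|^2-1)(|n_\pm|^2-2m\cdot n_\pm).
$$
The last factor is negative and $|n_\pm|$ is periodic, so $|n_\pm|=1$. Thus $n_-$ and $-n_+$ are twisted solutions of the first equation in \eqref{Bike}. They represent the two eigenlines of $e^{\ka\ell/2}M$. The eigenvalues are $\zeta$ and $\zeta^{-1}$, where
$$
|\zeta|=\exp\Big(\frac{\ka\ell}2-\frac\ka4\int_0^\ell|m-n_-|^2dx\Big).
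$$
The spectral projection for $\zeta$ is $(1+n_-\cdot\sigma)(1+n_+\cdot\sigma)$ divided by its trace. Therefore
$$
\frac w\Delta=\frac{\zeta^2-1}{\zeta^2+1}\cdot\frac{n_-+n_++i\,n_-\times n_+}{1+n_-\cdot n_+}.
$$
By \eqref{Good} and \eqref{Fix}, $n_\pm=m_\pm+\beta_\pm m+O(\eta^3)$ with scalar functions $\beta_\pm=O(\eta^2)$. Hence $n_-\times n_+=m_-\times m_++O(\eta^3)=O(\eta)$ and $n_-\cdot n_+=1+O(\eta^2)$. We obtain
$$
K_\ka=\frac{|\Delta|^2}{|\Delta|^2+\ka^{-1}}\Big(\frac\ka2\,m_-\times m_++O(\ka^{-1/5})\Big).
$$

We have $|m-n_-|\le|m-m_-|+C\eta^2$ and $\E\,\ka\|m-m_-\|_{L^2}^2\le C$. So $1/|\Delta|$ is bounded in probability. The first factor, which lies in $[0,1]$, therefore tends to $1$ in probability. Finally,
$$
\frac\ka2\,m_-\times m_+=\int_0^\infty\!\!\int_0^\infty\frac{\ka^3(a+b)}2e^{-\ka(a+b)}\,j_{a+b}(\cdot-a)\,da\,db .
$$
The weight is a probability density which concentrates at the origin on the scale $1/\ka$. By Lemma \ref{Current} and \eqref{Moments}, the pairing of this expression with $\vp$ tends to $\ip{\vp,j}$ in $L^2(\mu)$.
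\end{proof}

For existence we use a compactness argument of the type introduced in \cite{AC}. Let $\cB$ be the set of twisted $u$ with $|u|\le1$ almost everywhere. It is compact in $H^{-1}$. For smooth twisted $\vp$, the function
$$
g_{\vp,\delta}(u)=\ip{\vp_x,j_\delta(u^\eps)},\qquad\eps=\delta^3,
$$
is continuous on $\cB$. By Lemma \ref{Current} and \eqref{Moments} it differs from $\ip{\vp_x,j}$ by $O(\delta^{1/2})$ in $L^2(\mu)$.

\begin{lem}\label{Compact}
Let $m^N$ be stationary processes with continuous paths in $\cB$, whose one-time laws converge weakly to $\mu$. Suppose that for each smooth twisted $\vp$ we have $\frac d{dt}\ip{\vp,m^N}=-Y^N_\vp(m^N)$, where
\begin{equation}\label{Consistent}
\lim_{\delta\to0}\limsup_{N\to\infty}\E\big|(Y_\vp^N-g_{\vp,\delta})(m^N(0))\big|^2=0 .
\end{equation}
Then the sequence is tight in $C(\R,\cB)$. Every limit is a stationary weak solution with one-time law $\mu$ and with the regularity stated in Theorem \ref{MainOne}.
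\end{lem}

\begin{proof}
By stationarity and \eqref{Consistent}, each $\ip{\vp,m^N}$ is bounded in mean square in $H^1_{loc}(\R)$. Since $\cB$ is compact, this gives tightness. A limit $m$ is stationary with one-time law $\mu$. The expression
$$
\Big|\ip{\vp,m(t)-m(0)}+\int_0^tg_{\vp,\delta}(m(\tau))\,d\tau\Big|
$$
is a bounded continuous function of the path. By \eqref{Consistent}, its expectation tends to zero with $\delta$. Hence $m_t=\pa_xj(m)$ almost surely.

By \eqref{Moments}, $\|j^\eps_x(x)\|_{L^p(\mu)}\le C_p\eps^{-3/2}$. Comparing $m$ with $m^\eps$ gives
$$
\|m(t,x)-m(s,x)\|_{L^p}\le C_p(\eps^{1/2}+|t-s|\eps^{-3/2}).
$$
Take $\eps=|t-s|^{1/2}$ and apply Kolmogorov's criterion. The continuous modification agrees with $m$ at all times, since both are continuous in $H^{-1}$.
\end{proof}

We can now prove the main result of this section.

\begin{proof}[Proof of Theorem \ref{MainOne}]
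Let $m$ be an admissible solution, and fix $t$, $\ka$ and a smooth twisted $\vp$. The path $\tau\mapsto m^\eps(\tau)$ is absolutely continuous in $C^0$, with derivative $j^\eps_x$. Put $y(\tau)=\Phi_{t-\tau}m^\eps(\tau)$. Lemma \ref{Key}, with $u=m^\eps(\tau)$ and $k=j^\eps(\tau)$, gives
$$
\frac d{d\tau}\ip{\vp,y}=\ip{\vp_x,K_\ka(y)-R_{t-\tau}j^\eps-\omega_{t-\tau}}+O(\|r^\eps(\tau)\|_{H^{-1}}).
$$
Integrate in $\tau$ and let $\eps\to0$, keeping $\ka$ fixed. The error tends to zero in mean, by admissibility and Lemma \ref{Current}. In the main term, $m^\eps\to m$ in $C^0$, the rotations converge in $C^1$, and $j^\eps\to j$ in $H^{-1}$. By dominated convergence and \eqref{Conn},
$$
\ip{\vp,m(t)-\Phi^\ka_tm(0)}=\int_0^t\ip{\vp_x,(K_\ka-j)(\Phi^\ka_{t-\tau}m(\tau))}\,d\tau .
$$
By Lemma \ref{Inv}, the law of $\Phi^\ka_{t-\tau}m(\tau)$ is at most $C\mu$, where $C$ is the admissibility constant and so is independent of $\ka$. Therefore
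\begin{equation}\label{Unique}
\E\big|\ip{\vp,m(t)-\Phi^\ka_tm(0)}\big|\le C|t|\,\|\ip{\vp_x,K_\ka-j}\|_{L^1(\mu)} .
\end{equation}
By Lemma \ref{Static} the right side tends to zero. Thus $\Phi_t^\ka m(0)\to m(t)$ in probability in $\cB$.

By Lemmas \ref{Inv} and \ref{Static}, Lemma \ref{Compact} applies to the processes $\Phi^N_tm_0$, where $m_0$ has law $\mu$. It produces a stationary admissible solution. By \eqref{Unique} at rational times and by continuity, its path is a Borel function of its initial value. We call this function $\Psi$. This proves (1) and the invariance of $\mu$, and it shows that $\Phi^\ka_t\to\Psi_t$ in $\mu$-measure. Now \eqref{Unique} gives (3). The group law follows by applying (3) to $t\mapsto\Psi_{t+s}m_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Chain}]
The chain is Hamiltonian, so $m^N$ is stationary. By Theorem \ref{MainOne}(3) it suffices to verify the hypotheses of Lemma \ref{Compact}, with
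$$
Y^N_\vp=\ip{h^{-1}(\vp(\cdot+h)-\vp),j_h}.
$$

Consider the stationary random walk on $S^2$ with kernel proportional to $e^{a\cdot b/h}$. On spherical harmonics of degree $l$ its eigenvalue is
$$
\alpha_l=I_{l+1/2}(1/h)/I_{1/2}(1/h)=1-\tfrac12l(l+1)h+O_l(h^2).
$$
The modified Bessel functions satisfy $I_{s+1}(x)/I_s(x)\le x/(x+s)$ for $s\ge0$ and $x>0$ \cite{Amos}. So $\alpha_l^n\le\prod_{i=1}^l(1+(i-\frac12)nh)^{-1}$. By dominated convergence, the $n$-step kernel tends uniformly to $p_x$ when $nh\to x>0$. Hence the finite-dimensional distributions of $m^N(0)$ converge to those of $\mu$. So do the joint moments of the variables $\ip{\vp,m^N(0)}$, which gives weak convergence on $\cB$. Moreover, on half of the circle the spins have a uniformly bounded density with respect to the walk. Local moments may therefore be estimated for the walk.

The steps of the walk have conditional mean and variance $O(h)$, and the vectors $S_i\times S_{i+1}$ are martingale differences. Thus
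$$
\E\ip{f,j_h}^2\le C\|f\|_{L^2}^2,\qquad \E\|m^N-(m^N)^\eps\|_{L^2}^2\le C(\eps+h).
$$
For $n=\lfloor\delta/h\rfloor$ write $S_i\times S_{i+n}=\sum_{0\le a<n}S_{i+a}\times S_{i+a+1}+\xi_i$, where
$$
\xi_i=\sum_{0\le a<n}(S_i-S_{i+a})\times(S_{i+a+1}-S_{i+a}).
$$
Then $\E|\xi_i|^2\le C\delta^2$, and $\xi_i$ has mean zero given the walk up to time $i$. As in Lemma \ref{Current}, this gives $\E\ip{\vp_x,j_{nh}-j_h}^2\le C_\vp\delta$. Mollifying the argument of $j_{nh}$ costs $C\delta^{-2}(\eps+h)$ in mean square. Since $\eps=\delta^3$ and $nh\to\delta$, we obtain \eqref{Consistent}.
\end{proof}

\section{White noise on the circle}\label{SecNoise}

We now pass to the parallel frame $O=(e_1,e_2,m)\in SO(3)$. Given white noise $q=dB/dx$ and an initial frame, the development solves the Stratonovich system
$$
dm=e_1\circ dB^1+e_2\circ dB^2,\qquad de_a=-m\circ dB^a .
$$
Then $m$ is a Brownian motion on $S^2$, and $B$ is recovered almost surely from $m$ and $O(0)$ \cite[Chapters 2--3]{Hs}. For the noises below we perform this construction one period at a time.

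Let $\cP_\theta$ be the law of the development of $e^{-i\theta x}\phi$, where $\phi$ is periodic white noise and $O(0)$ is an independent Haar distributed frame. This law is invariant under rotations and translations, and on an interval of length $\ell$ it equals $\W$. Let $Q_\gamma$ be the rotation through $\gamma$ about the third axis. Since $q(x+\ell)=e^{-i\theta\ell}q(x)$, we have
\begin{equation}\label{Hol}
O(x+\ell)=A\,O(x)\,Q_{\theta\ell},\qquad A:=O(\ell)Q_{-\theta\ell}O(0)^{-1}.
\end{equation}
Thus $m$ is twisted by $A$, and $\theta\ell$ is the holonomy angle of its parallel frame. Both $A$ and $e^{i\theta\ell}$ are almost surely determined by $m$.

Let $\cP$ be the average of $\cP_\theta$ over $\theta\in[0,2\pi/\ell)$. Under $\cP$, given $m|_{[0,\ell]}$, the twist is uniform among the rotations taking $m(0)$ to $m(\ell)$. Comparison with the definition of $\mu_A$ gives
\begin{equation}\label{Mix}
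\cP=\int_{SO(3)}Z_A\,\mu_A\,dA .
\end{equation}
The maps $\Phi_t^\ka$ are jointly measurable in $(A,m)$ and commute with rotations. Hence so do the maps $\Psi_t$, up to null sets, and they preserve $\cP$.

\begin{lem}\label{HolCons}
For each $t$, the map $\Psi_t$ preserves $\theta$, $\cP$-almost surely.
\end{lem}

\begin{proof}
By Lemma \ref{Key}, $|\frac d{dt}\Delta(m^\eps)|\le C\|r^\eps\|_{H^{-1}}$. So $\Delta$ is conserved for each $\ka$, and it suffices to recover $\theta$ from these quantities.

Let $\mathsf O(x)\in SU(2)$ be a continuous lift of $O(x)$. For a solution $\psi$ of \eqref{Lax} with $|\psi(0)|=1$, put $\chi=e^{-\ka x/2+x/4}\mathsf O^{-1}\psi$. On $[0,\ell]$ this satisfies $|\chi|\le e^{\ell/4}$ and the It\^o equations
$$
d\chi_1=\tfrac12\chi_2\,d\bar B,\qquad d\chi_2=-\ka\chi_2\,dx-\tfrac12\chi_1\,dB .
$$
Thus $\E|\chi_2(x)|^2\le C(e^{-2\ka x}+\ka^{-1})$ and $\E|\chi_1(\ell)-\chi_1(0)|^2\le C/\ka$. The transfer matrix for $\chi$ over $[0,\ell]$ therefore tends to $\operatorname{diag}(1,0)$ in probability. By \eqref{Hol}, $\mathsf O(\ell)=\pm\mathsf A\mathsf O(0)e^{-i\theta\ell\sigma_3/2}$. It follows that
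$$
4\Delta^2\to e^{-\ell/2}e^{-i\theta\ell}\quad\hbox{in probability as }\ka\to\infty. \qedhere
$$
\end{proof}

The next lemma is the space-time transformation of \cite{RRS} for constant holonomy, written in terms of the map so that it applies to weak solutions.

\begin{lem}\label{Galileo}
Let $m$ be a weak solution such that $r^\eps\to0$ in $L^2_{loc}(\R,H^{-1})$ along $\eps=2^{-n}$, and let $\lambda\in\R$. There is a unique continuous $\Gamma:\R^2\to SO(3)$ with
\begin{equation}\label{Flat}
\Gamma_x=\lambda m\times\Gamma,\qquad\Gamma_t=(\lambda j-\lambda^2m)\times\Gamma,\qquad\Gamma(0,0)=I .
\end{equation}
The map $\mathcal G_\lambda m(t,x)=(\Gamma^{-1}m)(t,x+2\lambda t)$ is a weak solution with a time-independent twist.
\end{lem}

\begin{proof}
Put $u=m^\eps$ and $k=j^\eps$, so that $u_t=k_x$. Split $r=r^\eps$ as in \eqref{Split}, and let $v=\lambda k-\lambda^2u+\lambda^2r_1$. The curvature of the connection $(\lambda u,v)$ is
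$$
f:=\lambda u_t-v_x+\lambda u\times v=\lambda^2r_0+\lambda^3u\times r_1,
$$
which tends to zero in $L^2_{loc}(\R^2)$. Define $\Gamma=\Gamma_\eps$ by solving $\Gamma_t=v\times\Gamma$ on $x=0$, starting from $I$, and then $\Gamma_x=\lambda u\times\Gamma$. The matrix $\Gamma^{-1}(\Gamma_t-v\times\Gamma)$ vanishes at $x=0$ and has $x$-derivative $\Gamma^{-1}(f\times\Gamma)$. Hence
$$
\pa_t\Gamma_\eps=(\lambda k-\lambda^2u)\times\Gamma_\eps+o(1)\quad\hbox{in }L^2_{loc}(\R^2).
$$
Locally, $\Gamma_\eps$ is bounded in $L^\infty_tC^1_x\cap H^1_tH^{-1}_x$. So a subsequence converges locally uniformly, and by the equation in $x$ the $x$-derivatives converge too. The limit solves \eqref{Flat}.

If $\Gamma$ and $\Gamma'$ solve the two differential equations in \eqref{Flat}, then $\Gamma^{-1}\Gamma'$ is constant, by the Leibniz rule in $C_tH^1_x\cap H^1_tH^{-1}_x$. This gives uniqueness and convergence of the whole sequence, and so $\Gamma$ is measurable in $(m,\lambda)$. Taking $\Gamma'=A^{-1}\Gamma(t,x+\ell)$ shows that $\Gamma(t,x+\ell)^{-1}A\Gamma(t,x)$ is constant. This is the twist of $\Gamma^{-1}m$.

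Since $k\times u=u_x-r$ and $\Gamma_\eps^{-1}u_x=\pa_x(\Gamma_\eps^{-1}u)$, we have in distributions
\begin{align*}
\pa_t(\Gamma_\eps^{-1}u)&=\Gamma_\eps^{-1}(k_x-\lambda k\times u)+o(1)\\
&=\pa_x(\Gamma_\eps^{-1}k)-2\lambda\,\Gamma_\eps^{-1}(k\times u)+o(1)\\
&=\pa_x(\Gamma_\eps^{-1}k)-2\lambda\,\pa_x(\Gamma_\eps^{-1}u)+o(1).
\end{align*}
The identity \eqref{Gauge} is local. For $R=\Gamma^{-1}$ it gives $j(\Gamma^{-1}m)=\Gamma^{-1}j(m)$, because $\omega=-\lambda\Gamma^{-1}m$. Let $\eps\to0$. The translation by $2\lambda t$ then removes the first order term.
\end{proof}

Suppose that $m(t)$ is a development of $q(t)$ with frame $O$. Up to a constant rotation, $\Gamma(t,\cdot)$ is a $C^1$ adapted functional of $m(t)$. The Stratonovich product rule, applied on each period, shows that $\Gamma^{-1}OQ_{\lambda x}$ is a parallel frame along $\Gamma^{-1}m$. Consequently
\begin{equation}\label{Boost}
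\mathcal G_\lambda m(t)\ \hbox{ is a development of }\ e^{-i\lambda x}q(t,x+2\lambda t).
\end{equation}

\begin{proof}[Proof of Theorem \ref{MainTwo}]
The estimates in Lemma \ref{Current} are local. So the hypothesis of Lemma \ref{Galileo} holds almost surely for a random weak solution whose laws are at most $C\cP$, or at most $C\cP_0$, on bounded time intervals.

First we prove existence. Let $m(t)=\Psi_tm_0$, where $m_0$ has law $\cP$. By Lemma \ref{HolCons}, given $\theta$, the map $m(t)$ has law $\cP_\theta$. By \eqref{Boost}, the weak solution $\mathcal G_{-\theta}m$ is at time $t$ a development of $e^{i\theta x}q(t,x-2\theta t)$. Given $\theta$, the class of this distribution has law $\nu$. We have thus found an admissible solution all of whose one-time laws equal $\nu$.

Next let $[q(t)]$ be any admissible solution, with development $m$. After an independent Haar rotation, the laws of $m(t)$ are at most $C\cP_0$. Choose $\theta$ uniformly in $[0,2\pi/\ell)$, independently of $m$. Let $\tilde m$ be $\mathcal G_\theta m$ followed by a second independent Haar rotation. By \eqref{Boost} and the translation invariance of $\nu$, the laws of $\tilde m(t)$ are at most $C\cP$.

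By \eqref{Mix}, conditioned on its twist $A$, the process $\tilde m$ is admissible for $\mu_A$, with a constant depending on $A$. One checks this at rational times and extends it by continuity. Theorem \ref{MainOne} gives $\tilde m(t)=\Psi_t\tilde m(0)$. Since $\Psi_t$ commutes with rotations, \eqref{Boost} now yields
$$
[q(t)]=\Sigma_t(\theta,[q(0)])\quad\hbox{almost surely},
$$
for a Borel function $\Sigma_t$ which does not depend on the solution.

Apply this to the solution found in the first step. Since $\theta$ is independent of that solution, Fubini's theorem shows that $\Sigma_t(\theta,\cdot)$ is $\nu$-almost everywhere the same map for almost all $\theta$. Call this map $\Sigma_t$. It preserves $\nu$ and gives every admissible solution. The group law follows from uniqueness, applied to a time translate.
\end{proof}

\section{Brownian maps of the real line, and other targets}\label{SecOther}

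We close by noting where the argument uses the circle and the sphere. We make no claims about the cases below.

On the real line there is no holonomy matrix. One can still try to define the auxiliary current by $\ka\,n_-\times n_+/(1+n_-\cdot n_+)$. However, \eqref{Good} almost surely fails somewhere on $\R$, so our proof gives no lower bound for the denominator. The auxiliary flows are then no longer given by an ordinary differential equation in $C^0$.

The defocusing NLS corresponds to maps into the hyperbolic plane. A Lax pair is still available there, but we used compactness of the target both to normalize the Gibbs measure and to make the auxiliary flows global. For a general K\"ahler target the equation need not be in divergence form, and we know of no substitute for the flows $\Phi^\ka_s$.

\end{document}
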